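\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\codim}{codim}
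\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Tangential curves, dilations and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper asks how much the symplectic topology of an algebraic variety knows about its rational curves. The model for results of this kind is a theorem of Koll\'ar \cite{Kollar98} and Ruan \cite{Ruan}: \medskip

\emph{A smooth projective variety is covered by rational curves if and only if some genus zero Gromov--Witten invariant, in a non-zero class and with a point insertion, does not vanish.} \medskip

We take this theorem further in two directions: to affine varieties, and to rational connectedness. \medskip

Consider first a smooth affine variety $U\subset\C^N$. Gromov--Witten theory is now replaced by symplectic cohomology, and rational curves by non-constant polynomial maps $\C\to U$. If these cover $U$, it is called \emph{$\A^1$-uniruled}. The simplest example is $\C^n$, whose symplectic cohomology vanishes. The affine quadric $T^*S^n$, $n\geq2$, is also covered by lines, but its symplectic cohomology is the string topology of $S^n$. Here the lines show up only through the circle action, as the dilation of Seidel and Solomon \cite{SS}. Zhou \cite{Zhou} generalized dilations to \emph{semi-dilations}, which are recalled in section 2. Building on work of McLean \cite{McLean}, he showed that an affine variety with a semi-dilation is $\A^1$-uniruled. Versions of the converse were raised by him and by Li \cite{Li}.

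\begin{quest} Does every $\A^1$-uniruled smooth affine variety admit a semi-dilation? \end{quest}

A natural source of classes is Pomerleano's proposal \cite{Pom12} to compactify $U$ by a divisor and to count disks which meet it at one point, with prescribed tangency. As he explains, spheres may bubble off inside the divisor, where they cannot be made regular, and he imposes monotonicity conditions to control them. The log PSS maps of Ganatra and Pomerleano \cite{GP1,GP2} restrict either the energy or the spheres in the compactification, and \cite{Pom21} treats log nef pairs. We keep the complex structure integrable near the point of tangency and control the limits by algebraic geometry. This needs no hypothesis on $U$ and no virtual techniques.

Let $d(U)$ be the least $d$ such that every point of $U$ lies on a polynomial curve of degree at most $d$. Let $\fc(U)$ be the least action of a semi-dilation for the Fubini--Study form (Definition \ref{def:cap}). Either number may be infinite.

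\begin{thm}\label{thm:affine} A smooth connected complex affine variety $U\subset \C^N$ of positive dimension admits a semi-dilation over $\Q$ if and only if it is $\A^1$-uniruled. More precisely, $\fc(U)=d(U)$. \end{thm}

This yields restrictions on the symplectic topology of affine varieties, of the kind asked for in \cite[section 8]{Pom12}.

\begin{cor}\label{cor:lag} Let $U$ be $\A^1$-uniruled and let $L\subset U$ be a closed, connected, spin, exact Lagrangian. Then the image of $[L]$ in $H_*(B\pi_1L;\Q)$ is zero. In particular $L$ is not aspherical. \end{cor}

Now consider projective varieties. Koll\'ar \cite{Kollar98} conjectured that rational connectedness, like uniruledness, is invariant under symplectic deformation equivalence. For threefolds this was proved by Voisin \cite{Voisin} in the Fano case and by Tian \cite{Tian} in general. We prove the Fano case in every dimension.

\begin{thm}\label{thm:kollar} A smooth projective variety which is symplectically deformation equivalent to a Fano manifold is rationally connected. \end{thm}

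Both theorems rest on the same positivity. Parameterized curves through a general point form a cone under rescaling of the domain, and the invariants that we compute are degrees of this cone. In the Fano case the statement is the following. Recall that a non-constant map $f:\PP^1\to X$ is \emph{free} if $f^*TX$ is nef.

\begin{thm}\label{thm:fano} Let $X$ be a Fano manifold and let $\beta\in H_2(X;\Z)$ satisfy $c_1(\beta)\geq2$. The descendant invariant $N_\beta=\langle\psi^{c_1(\beta)-2}\pt\rangle_{0,1,\beta}$ is positive if $\beta$ is the class of a free map, and is zero otherwise. \end{thm}

The closest earlier result is due to Mandel \cite{Mandel}, who used an anticanonical divisor to express these invariants as naive counts of curves. Non-negativity in that setting is his. For flag varieties, the interpretation as a degree goes back to Braverman \cite{Braverman}. \medskip

Section 2 sets up the Floer theory. Section 3 proves a dimension estimate for limits of tangential arcs, by a count in the style of Denef and Loeser \cite{DL}. The idea of feeding subvarieties of jet spaces into a PSS map was announced by McLean in lectures on the arc--Floer conjecture. A general comparison of symplectic cohomology with formal loop spaces is conjectured by Budur \cite{Budur}. \medskip

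Section 4 constructs our moduli spaces, and section 5 proves Theorem \ref{thm:affine}. Section 6 proves Corollary \ref{cor:lag} and discusses the stronger notion of dilation, which we obtain only under a topological hypothesis. Section 7 proves Theorems \ref{thm:fano} and \ref{thm:kollar}, and can be read independently. Section 8 deduces that quantum multiplication by $c_1$ has a positive eigenvalue on every Fano manifold, as mirror symmetry suggests.

\section{Background and Floer theoretic setup}

Floer complexes are $\Z/2\Z$-graded with rational coefficients. We use the standard analysis of Floer's equation (Fredholm theory, gluing of regular broken solutions, coherent orientations) without reproving it.

Let $U\subset\C^N$ be a smooth connected closed subvariety of dimension $n\geq 1$, with complex structure $J_0$. A \emph{polynomial curve through $x$} of degree at most $d$ is a non-constant map
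$$\gamma(\tau)=x+a_1\tau+\dots+a_d\tau^d$$
with values in $U$. Up to rescaling $\tau$, the pairs $(x,(a_j))$ form a closed subset of the product of $U$ with a weighted projective space. So the points $x$ which occur form a Zariski closed set. Since $U$ is not a countable union of proper subvarieties, it is $\A^1$-uniruled exactly when $d(U)<\infty$. Put
$$\phi=\tfrac12\log(1+|x|^2),\qquad \lambda=-\tfrac1{2\pi}\,d\phi\circ J_0,\qquad \omega=d\lambda .$$
The area of a polynomial curve is then its degree.

\begin{lem}\label{lem:loj} For $t_0$ large, $W=\{\phi\le t_0\}\subset U$ is a connected Liouville domain, and the Liouville flow identifies $U$ with a bounded open subset of the completion $\widehat W$. \end{lem}

Choose a semialgebraic curve $p(r)$ such that $p(r)$ minimizes $|d\phi|_\omega$ on $U\cap\{|x|=r\}$. It converges in $\PP^N$ and has a Puiseux expansion, so $|p'(r)|_\omega\le Cr^{-1-\alpha}$ for some $\alpha>0$. Since $d\phi(p'(r))=r/(1+r^2)$, we get $|d\phi|_\omega\geq C'e^{\alpha\phi}$ outside a compact set, with $C'>0$. The Liouville field is $\nabla\phi/2\pi$. It therefore has no zeros outside $W$, and takes $\partial W$ to infinity in $U$ in bounded time. \qed \medskip

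Let $R$ be the radial coordinate on $\widehat W$, with $R=1$ on $\partial W$. Choose $1<R_1<R_2$ with $\{R\le R_2\}\subset U$, and a point $x$ in the interior of $W$. In suitable holomorphic coordinates $\zeta$ centered at $x$, the function $\phi$ is the sum of a pluriharmonic function, a multiple of $|\zeta|^2$, and a term $O(|\zeta|^3)$. After cutting off the last term, $\omega$ is standard near a small closed ball $B$ around $x$. By Moser's argument this does not affect the invariants below.

We recall equivariant symplectic cohomology, following \cite{BO,GH}. Let $w(s)$ denote negative gradient lines of $\sum_j j|w_j|^2$ on $S^{2m+1}$. The critical circles pass through the basis vectors $e_0,\dots,e_m$. \emph{Admissible data} consist of Hamiltonians $H_{w,t}\geq0$ and compatible almost complex structures $J_{w,t}$ on $\widehat W$, for $w\in S^{2m+1}$ and $t\in\R/\Z$. They satisfy $H_{e^{2\pi i\theta}w,t}=H_{w,t+\theta}$, the same identity for $J$, and the following conditions.
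\begin{enumerate}[(a)]
\item On $W$, $H$ is a $C^2$-small Morse function, independent of $(w,t)$, whose only local minimum is $x$. Near $B$ we have $H=\varepsilon\pi|\zeta|^2$ with $0<\varepsilon<1$, and $J=J_0$.
\item Outside $W$, $H$ is a convex increasing function of $R$, up to a small perturbation near the non-constant orbits. For $R\geq R_1$ we have $H=\mu R-\mu'$, where $\mu$ is not a Reeb period, and $\lambda\circ J=dR$.
\item $H_{w(s),t}$ is non-increasing in $s$, and each $H_{e_j}$ is non-degenerate.
\end{enumerate}
Write $V_H=J\nabla H$ for the Hamiltonian vector field. The complex $C$ has generators $(y,j)$, where $y$ is a one-periodic orbit of $H_{e_j}$. Its differential $\partial$ counts pairs $(w,u)$ with
\begin{equation}\label{eq:floer} \partial_su+J(\partial_tu-V_H)=0 \end{equation}
modulo translation and rotation, for generic $J$. The output is at $s=-\infty$. The action $\cA=\int u^*\lambda-H\,dt$ of the loop $u(s,\cdot)$ satisfies
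\begin{equation}\label{eq:action} \frac{d\cA}{ds}=\int_{S^1}\big(|\partial_su|^2-\partial_sH\big)\,dt\ \geq\ \int_{S^1}|\partial_su|^2dt. \end{equation}
Non-constant orbits have positive action, $x$ has action zero, and the other constant orbits have negative action. So the constant orbits span a subcomplex, and we denote the quotient by $C_+$. In the limit over $m$ and $H$ we obtain a group $SH^*_{+,S^1}(W)$ and a connecting map
$$\delta:SH^*_{+,S^1}(W)\to H^{*+1}(W)\otimes\Q[\su^{-1}].$$
Let $\eta(\xi)\in\Q$ be the coefficient of $1\otimes\su^0$ in $\delta\xi$. For a cocycle $\xi\in C_+$, it is the coefficient of $(x,m)$ in $\partial\xi\in C$.

\begin{defn}\label{def:cap} A \emph{semi-dilation} is a class $\xi$ with $\eta(\xi)=1$. We let $\fc(W)$ be the infimum of the numbers $a$ such that there is a semi-dilation of action at most $a$, and we put $\fc(U)=\sup_W\fc(W)$, where $W$ runs over the domains of Lemma \ref{lem:loj}. \end{defn}

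This is a variant of the first capacity of \cite{GH}. Like that capacity, it scales linearly with $\lambda$ and is monotone under inclusions of Liouville domains, because transfer maps commute with $\delta$ and respect the action filtration. By Lemma \ref{lem:loj}, $\fc(U)$ is therefore finite if and only if one, and hence every, $W$ admits a semi-dilation.

\section{Tangential arcs and their limits}

Choose an algebraic complement $\nu$ to $TU$ in $U\times\C^N$, of rank $n'=N-n$. By resolution of singularities there is a smooth projective $X\supset U$ such that:
\begin{enumerate}[(a)]
\item $D=X\setminus U=\bigcup D_j$ is a strict normal crossings divisor, and some divisor $\sum\kappa_jD_j$ with all $\kappa_j>0$ is very ample;
\item the inclusion $U\subset\C^N$ extends to a morphism $X\to\PP^N$;
\item $\nu$ extends to a subbundle of $X\times\C^N$.
\end{enumerate}

An \emph{arc} is a holomorphic germ $\gamma:(\C,0)\to X$ not contained in $D$. Its \emph{contact vector} $v$ lists its intersection numbers with the $D_j$, and we put $|v|=\sum v_j$. By (b), its pole order as a map to $\C^N$ is a linear function of $v$ with positive coefficients. Let $J_kX$ be the variety of jets modulo $z^k$, of dimension $nk$. For $k>|v|$, the jets with contact vector $v$ form a smooth subvariety $\cC_v\subset J_kX$ of codimension $|v|$. Its tangent vectors at $\gamma$ are the jets of sections of $\gamma^*TX(-\log D)$. We identify a subset of $J_kX$ with its preimage in higher jet spaces; this preserves codimension.

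\begin{defn} A \emph{degeneration} of arcs with contact vector $v$ is a sequence of holomorphic maps $\gamma_i$ from a fixed closed disk to $X$, which meet $D$ only at $0$, have contact vector $v$ there, and converge locally uniformly on the punctured disk to a map $\gamma$ with values in $U$. \end{defn}

The limit is meromorphic, of no larger pole order, so it is an arc with some contact vector $v'$. Embed $X$ by $[1:F_1:\dots:F_M]$ using $\sum\kappa_jD_j$, where the $F_a$ are regular functions on $U$. The vectors $z^{\kappa\cdot v}(1,F(\gamma_i))$ are holomorphic and converge uniformly. This gives the following alternative:
\begin{equation}\label{eq:alt} \text{either $v'=v$ and $\gamma_i\to\gamma$ uniformly in $X$, \quad or \quad $\kappa\cdot v'<\kappa\cdot v$.} \end{equation}
For $i$ large, the disks $\gamma_i$ and $-\gamma$ form a sphere of class $A_i$, with $A_i\cdot D_j=v_j-v_j'$. We say that the degeneration has \emph{Chern number} $c$ if $c_1(TX)\cdot A_i=c$ for all large $i$. This number may be very negative. The next lemma says that the limit then satisfies correspondingly many conditions.

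\begin{lem}\label{lem:jets} Fix $v'\neq v$ and $c\in\Z$. There are an integer $k$ and a constructible set $Y\subset\cC_{v'}\subset J_kX$ with
$$\codim_{J_kX}Y\ \geq\ |v|+1-c$$
which contains the jet of every arc with contact vector $v'$ that is the limit of a degeneration with contact vector $v$ and Chern number $c$. \end{lem}

We thicken arcs in the direction of $\nu$, so that they can be compared inside a single vector space. Put $\cO=\C[[z]]$, and let $d$ bound the pole orders for $v$ and $v'$. Below, $C$ denotes constants depending only on $d$ and the choices made above, and $q$ is an integer much larger than these constants.

The isomorphism $TU\oplus\nu\to U\times\C^N$ is meromorphic on $X$. Let $\sum\epsilon_jD_j$ be the divisor of its determinant, so that
\begin{equation}\label{eq:det} c_1(TX)+c_1(\nu)=-\textstyle\sum\epsilon_j[D_j]. \end{equation}
Along an arc $\gamma$ with contact vector $v$, it is given in local frames by a matrix $L_\gamma$ over $\C((z))$. Both $L_\gamma$ and its inverse have pole order at most $C$, and $\det L_\gamma$ has order $\epsilon\cdot v$.

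Let $\cE_v$ be the variety of jets modulo $z^{4q}$ of pairs $(\gamma,\mathbf n)$, where $\gamma$ has contact vector $v$ and $\mathbf n$ is a section of $\gamma^*\nu$ divisible by $z^{2q}$. It is a vector bundle of rank $2qn'$ over $\cC_v\subset J_{4q}X$. Addition in $\C^N$ defines a morphism
$$\Psi_v:\cE_v\to z^{-d}\cO^N/z^{3q}\cO^N,\qquad (\gamma,\mathbf n)\mapsto\gamma+\mathbf n .$$
We define $\Psi_{v'}$ in the same way. \medskip

\emph{Step 1: the fibres.} Suppose that $\gamma+\mathbf n\equiv\tilde\gamma+\tilde{\mathbf n}$ modulo $z^{3q}$. Then $\gamma\equiv\tilde\gamma$ modulo $z^{2q}$ in $\C^N$. Applying the polynomials $F_a$, we see that the two arcs agree in $X$ modulo $z^{2q-C}$. In particular they have the same contact vector, so the images of $\Psi_v$ and $\Psi_{v'}$ are disjoint.

Let $h\in z^{2q-C}\cO^N$ be the difference of the two pairs in local coordinates on $X$ and a local frame of $\nu$. The coordinates of $\C^N$ have poles only along $D$, and $\mathbf n$ is divisible by $z^{2q}$. So Taylor's formula gives
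$$(\tilde\gamma+\tilde{\mathbf n})-(\gamma+\mathbf n)=L_\gamma h+O(z^{4q-C}).$$
It follows that $L_\gamma h\in z^{3q}\cO^N$. Conversely, any $h$ with this property is divisible by $z^{3q-C}$, and defines a point of $\cE_v$ in the same fibre. The fibre is therefore $L_\gamma^{-1}(z^{3q}\cO^N)/z^{4q}\cO^N$, which has dimension $Nq+\epsilon\cdot v$. The same holds for $v'$.

Let $S\subset\cE_{v'}$ be the preimage of the closure of $\Psi_v(\cE_v)$. The complement of a constructible set in its closure has strictly smaller dimension. Hence
\begin{equation}\label{eq:S} \dim S\ \le\ \dim\cE_v-1+\epsilon\cdot(v'-v). \end{equation}

\emph{Step 2: limits lie under large fibres of $S$.} Let $\gamma_i\to\gamma$ be a degeneration as in the statement, and put $b=-c_1(\nu)\cdot A_i$. By \eqref{eq:det},
\begin{equation}\label{eq:b} \epsilon\cdot(v'-v)=c-b, \end{equation}
so $b$ depends only on $v$, $v'$ and $c$. Shrink the disk so that some linear projection $\pi:\C^N\to\C^{n'}$ is an isomorphism on every fibre of $\gamma^*\nu$. For large $i$, the determinant of $\pi$ on $\gamma_i^*\nu$ has no zeros on the boundary circle and has $b$ zeros inside, counted with multiplicity. The sections of $\gamma_i^*\nu$ therefore project onto a subspace of codimension $b$ in the holomorphic maps from the disk to $\C^{n'}$.

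Let $E_i$ be the intersection of this subspace with the polynomial maps of degree less than $2q$. After passing to a subsequence, $E_i$ converges to a subspace $E$ of dimension at least $2qn'-b$. If $P_i\in E_i$ converges to $P\in E$, then the sections $\pi^{-1}P_i$ of $\gamma_i^*\nu$ converge on the boundary circle to the section $\pi^{-1}P$ of $\gamma^*\nu$. So the Laurent coefficients of $\gamma_i+z^{2q}\pi^{-1}P_i$ converge to those of $\gamma+z^{2q}\pi^{-1}P$. This shows that $(\gamma,z^{2q}\pi^{-1}P)\in S$ for every $P\in E$. \medskip

Now let $Y\subset\cC_{v'}$ be the set of jets over which the fibre of $S$ is non-empty and has dimension at least $2qn'-b$. It is constructible, and it contains all the limits. By \eqref{eq:S} and \eqref{eq:b},
$$\dim Y\le(4qn-|v|+2qn')-1+(c-b)-(2qn'-b)=4qn-|v|-1+c.$$
This proves the lemma with $k=4q$. \qed

\section{Tangential thimbles}

In this section $d=d(U)$ is finite and $W$ is fixed. A polynomial curve extends to a map $\PP^1\to X$, and has a contact vector at $\tau=\infty$. The following lemma is well known; compare \cite[section 5]{KM}.

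\begin{lem}\label{lem:free} For $x$ in a dense Zariski open subset of $U$, every polynomial curve $\gamma$ through $x$ of degree at most $d$ satisfies $H^1(\PP^1,\gamma^*TX(-\log D)\otimes\cO(-1))=0$. \end{lem}

Partition the curves of degree at most $d$ into finitely many smooth families with constant contact vector. Take $x$ to be a regular value of $\gamma\mapsto\gamma(0)$ on each family. Tangent vectors to a family are sections of $\gamma^*TX(-\log D)$, so this bundle is generated by global sections at $0$. Hence it has no summand of negative degree. \qed \medskip

Choose such a point $x$ in the interior of $W$. Among the polynomial curves through $x$ of degree at most $d$, choose a contact vector $v$ which \emph{minimizes} $\kappa\cdot v$. By Lemma \ref{lem:free}, the curves through $x$ with contact vector $v$ form a smooth variety $\cP\subset\C^{dN}\setminus0$, with coordinates $(a_1,\dots,a_d)$. It is invariant under the $\C^*$-action in which $a_j$ has weight $j$. Let $e\geq1$ be the dimension of one of its components, and let $\cP^e$ be the union of the components of that dimension.

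Fix $m\geq dN$, and put $p=m+e-1$ and $\ell=d!$. Let
$$g=(g_0,\dots,g_p):\C^{dN}\to\C^{p+1}$$
be a generic tuple of polynomials of weight $\ell$. The polynomials of weight $\ell$ have no common zero except the origin, and $p\geq dN$, so $g^{-1}(0)=\{0\}$. Define also
$$\sigma:S^{2m+1}\to\C^{p+1}\setminus0,\qquad \sigma(w)=(w_0^\ell,\dots,w_m^\ell,0,\dots,0).$$

Take admissible data with $\mu'>d$. Restrict $H$ to $\{R\le R_2\}$, and extend it to $U$ as a non-decreasing function of $R$ which is constant outside a compact set. Let $\chi(s)$ be non-increasing, equal to $1$ for $s\le0$ and to $0$ for $s\geq1$. For a gradient line $w(s)$ we use the Hamiltonian $\chi(s)H_{w(s),t}$, which is non-increasing in $s$. We also choose compatible almost complex structures on $U$, depending equivariantly on $(w(0),s,t)$, such that:
\begin{enumerate}[(a)]
\item $J=J_0$ for $s\geq2$, near $B$, and outside a compact subset of $U$;
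\item $\lambda\circ J=dR$ on $\{R_1\le R\le R_2\}$ for $s\le0$;
\item on $\{R\le R_2\}$, the difference $J-J_{w(s),t}$ and its derivatives decay faster than any exponential as $s\to-\infty$.
\end{enumerate}
Put $\tau=e^{2\pi(s+it)}$ and $z=1/\tau$. The gradient lines with $w(-\infty)=e_j$ are parameterized by the value $w(0)$ in the cell
$$\Delta_j=\{w_j>0,\ w_{j+1}=\dots=w_m=0\}\cong\C^j.$$

\begin{defn} A \emph{thimble} with output $(y,j)$ is a point $w(0)\in\Delta_j$ together with a solution $u:\R\times S^1\to U$ of \eqref{eq:floer} for these data, which converges to $y$ as $s\to-\infty$ and has a pole of order at most $d$ at $z=0$. Its \emph{polar part} $\rho(u)\in\C^{dN}$ consists of the coefficients of $\tau,\dots,\tau^d$ in the Laurent expansion of $u$ on $\{s\geq2\}$.

For a smooth subvariety $Y\subset\cC_{v'}$ with $v'\neq0$, we let $\cM(y,j;Y)$ be the space of thimbles whose jet at $z=0$ lies in $Y$ and which satisfy
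\begin{equation}\label{eq:constraint} g(\rho(u))=r\,\sigma(w(0))\quad\text{for some }r>0. \end{equation}
We abbreviate $\cM(y,j)=\cM(y,j;\cC_v)$. \end{defn}

Both sides of \eqref{eq:constraint} have weight $\ell$ under simultaneous rotation of $w$ and $u$. So requiring $w(0)\in\Delta_j$ simply takes the quotient by the circle action.

\emph{From now on we only consider outputs of non-negative action}, which means that $y$ is non-constant or $y=x$. As $s\to\infty$ the action of $u(s,\cdot)$ tends to the pole order. By \eqref{eq:action}, all these actions lie in $[0,d]$, and the energy $\int|\partial_su|^2$ is at most $d$.

\begin{lem}\label{lem:bound} There are constants $s_1<0$ and $C$ such that every thimble stays in $\{R\le R_2\}$ for $s\le s_1$, and satisfies $|u|\le Ce^{2\pi ds}$ for $s\geq s_1$. \end{lem}

There is $s_0\in[s_1,0]$ with $\int|\partial_tu-V_H|^2dt\le d/|s_1|$ at $s=s_0$. On the collar $\{R_1\le R\le R_2\}$ we have $dR(V_H)=0$. So if $|s_1|$ is large, the loop $u(s_0,\cdot)$ cannot cross the collar, and it misses some regular value $R'\in(R_1,R_2)$ of $R\circ u$.

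We apply the argument of \cite[Lemma 7.2]{AS} to the compact surface $\Sigma=\{s\le s_0,\ R\circ u\geq R'\}$. Let $\partial'\Sigma$ be the part of its boundary where $R\circ u=R'$. There we have
$$u^*\lambda-H\,dt=\lambda(du-V_H\,dt)+\mu'\,dt,$$
and the first term on the right is non-positive on $\partial'\Sigma$ because $\lambda\circ J=dR$. If $\Sigma$ contains the circle $s=s_0$, then $\int_{\partial'\Sigma}dt=-1$. Stokes' theorem then bounds the energy on $\Sigma$ by $d-\mu'<0$, which is impossible. Otherwise $\int_{\partial'\Sigma}dt=0$, so $\partial_su=0$ on $\Sigma$, and $\Sigma$ must be empty. This proves the first claim.

Choose $C_0$ so that $|x|<C_0$ on $\{R\le R_2\}$, and so that $J=J_0$ and $dH=0$ where $|x|\geq C_0$. On $\{s\geq s_1\}$ the function $\max(\log|u|,\log C_0)-2\pi ds$ is subharmonic and bounded above. So it is bounded by its value at $s=s_1$. \qed \medskip

Call a thimble \emph{algebraic} if $u(\{s\le2\})\subset B$. Its output orbit is then $x$.

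\begin{lem}\label{lem:alg} An algebraic thimble with a pole has the same germ at $z=0$ as a unique polynomial curve through $x$, and this curve determines $u$. Every sufficiently small polynomial curve through $x$ of degree at most $d$ arises in this way. For contact vector $v$, the linearized operator, restricted to variations tangent to $\cC_v$, is complex linear and surjective. \end{lem}

Near $B$ the equation reads $\partial_s\zeta+i\partial_t\zeta+2\pi\varepsilon\chi(s)\zeta=0$. Multiplying $\zeta$ by $\exp(-2\pi\varepsilon\int_s^\infty\chi)$ turns it into the Cauchy--Riemann equation. This factor is at most $1$, and equals $1$ for $s\geq1$. We obtain a holomorphic map $\gamma:\C_\tau\to U$ with $\gamma(0)=x$, which agrees with $u$ for $s\geq1$ and so is polynomial. For small $\gamma$ the construction can be reversed, and the resulting $u$ converges to $x$ because $\varepsilon<1$. The same substitution identifies the linearized operator with the Dolbeault operator of $\gamma^*TX(-\log D)\otimes\cO(-1)$, and Lemma \ref{lem:free} applies. \qed \medskip

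For all $c\in\Z$ and all $v'\neq0$ of pole order at most $d$ with $\kappa\cdot v'<\kappa\cdot v$, partition the set given by Lemma \ref{lem:jets} into smooth connected subvarieties. We call these countably many varieties the \emph{limit strata}. A thimble extends over $z=0$ as a map to $X$. We write $\ind(u)$ for the real index of its linearized operator, with no condition imposed at $z=0$.

\begin{lem}\label{lem:trans} Let $g$ and $J$ be generic, and let $Y$ be either $\cC_v$ or a limit stratum. Then $\cM(y,j;Y)$ is cut out transversally, and its dimension at $u$ is
\begin{equation}\label{eq:dim} \ind(u)+2j-2\codim Y-(2p+1). \end{equation} \end{lem}

The polar part is a regular, nowhere vanishing function of the jet on $Y$, and at a non-zero point $g$ can be given any value. By Sard's theorem, for generic $g$ the condition \eqref{eq:constraint} cuts out submanifolds of codimension $2p+1$, transversally, in all the $Y\times\Delta_j$ and $\cP\times\Delta_j$. Together with Lemma \ref{lem:alg}, this proves the claim at algebraic thimbles when $Y=\cC_v$. If $Y$ is a limit stratum there are no algebraic thimbles, by the minimality of $\kappa\cdot v$.

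We are free to perturb $J$ where $s<2$, in the region $\Omega\subset U$ which lies inside $\{R=R_1\}$ and outside $B$. Equivariance is no constraint, since the circle acts freely on $S^{2m+1}$. We claim that a non-algebraic thimble has a point with $s<2$, $u\in\Omega$ and $\partial_su\neq0$. If $y=x$, this holds because $u$ leaves $B$ before $s=2$. If $y$ is non-constant and there is no such point, then $u(s,t)=y(t)$ for all $s<2$, which contradicts \eqref{eq:floer} for $1<s<2$.

A functional annihilating the image of the universal linearized operator, together with the linearized jet evaluation at $0$, solves the adjoint equation away from $z=0$. It vanishes near the point just found, and so vanishes away from $0$ by unique continuation. Since local holomorphic sections realize every jet, it is zero. Thus the universal moduli space submerses onto $J_kX\times\Delta_j$; compare \cite[section 6]{CM}. The Sard--Smale theorem finishes the proof. \qed

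\begin{lem}\label{lem:compact} Let $(w_i,u_i)$ be a sequence in the zero-dimensional part, or in the one-dimensional part, of $\cM(y,j)$, and let $r_i$ be the numbers in \eqref{eq:constraint}. After passing to a subsequence, one of the following holds.
\begin{enumerate}[(a)]
\item The sequence converges in $\cM(y,j)$.
\item The dimension is one, and the sequence converges to a rigid element of some $\cM(y',j')$ followed by a rigid trajectory from $(y',j')$ to $(y,j)$.
\item $y=x$, $r_i\to0$, and $u_i$ is algebraic for large $i$.
\end{enumerate} \end{lem}

By Lemma \ref{lem:bound} and the exactness of $\omega$ on $U$, a subsequence converges to a thimble $(w,u)$, with output $(y',j')$, followed by a possibly empty chain of Floer trajectories. Here we rotate the limit so that $w(0)\in\Delta_{j'}$. The action of $y'$ is at least that of $y$. Near $z=0$ the $u_i$ form a degeneration, and $\rho(u_i)\to\rho(u)$ by Cauchy's formula. Hence $r_i$ converges to some $r\geq0$.

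Suppose that $r>0$. Then $u$ satisfies \eqref{eq:constraint}, and its contact vector $v'$ is non-zero. Assume that $v'\neq v$. Additivity of the index gives
$$\ind(u_i)+2j=\ind(u)+2j'+2c_1(TX)\cdot A_i+I,$$
where $I\geq0$ is the total index of the chain. The left side is independent of $i$, so the degeneration has a Chern number $c$. By \eqref{eq:alt} and Lemma \ref{lem:jets}, $u$ lies in $\cM(y',j';Y)$ for a limit stratum with $\codim Y\geq|v|+1-c$. By \eqref{eq:dim}, the dimension of that space at $u$ is at most
$$\big(\ind(u_i)+2j-2|v|-(2p+1)\big)-2-I<0,$$
which is a contradiction. So $v'=v$, and by \eqref{eq:alt} the convergence holds in $X$ across $z=0$. Each trajectory in the chain has index at least one, so (a) or (b) holds.

Suppose that $r=0$. Then $\rho(u)=0$, so $u$ has no pole and its action tends to $0$ as $s\to\infty$. By \eqref{eq:action}, $y=y'=x$ and $u$ is constant. Thus the action of $u_i(3,\cdot)$ tends to $0$, and so does the energy of $u_i$ on $\{s\le3\}$. If infinitely many $u_i$ met $\partial B$ in $\{s\le2\}$, translates of them would converge to a solution of zero energy meeting $\partial B$. The only such limit on a bounded interval is the constant $x$, and no periodic orbit meets $\partial B$. So (c) holds. \qed

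\section{The criterion for uniruledness}

Theorem \ref{thm:affine} follows from the two propositions of this section, together with the remarks after Definition \ref{def:cap}.

\begin{prop} If $d(U)$ is finite, then $\fc(W)\le d(U)$ for every $W$. \end{prop}

We orient the moduli spaces relative to the orientation line of the output, as for the ordinary PSS map of $X$. We use the complex orientations of $\Delta_j$, of the normal bundle of $\cC_v$, and of $\C^{p+1}$. By Lemma \ref{lem:compact}, the zero-dimensional part $\cM_0(y,j)$ is finite for non-constant $y$. Define
$$\xi=\sum_{y\text{ non-constant},\ 0\le j\le m}\#\cM_0(y,j)\cdot(y,j).$$
All its terms have action at most $d$.

If $y$ is non-constant, the ends of the one-dimensional part of $\cM(y,j)$ are of type (b), with $y'$ non-constant. By gluing, each such broken configuration is exactly one end. So $\xi$ is a cocycle in $C_+$.

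Now consider the one-dimensional part of $\cM(x,m)$. In an end of type (b) we cannot have $y'=x$. Indeed, a trajectory from $(x,j')$ to $(x,m)$ is constant in $U$, and has even index $2(m-j')$. So the signed number of ends of type (b) is $\pm\eta(\xi)$.

It remains to count the ends of type (c). By Lemmas \ref{lem:alg} and \ref{lem:compact}, the part of the moduli space where $r$ is small consists of the solutions of
$$g(\gamma)=r\,\sigma(w),\qquad(\gamma,w)\in\cP^e\times\Delta_m .$$
Only $\cP^e$ occurs because the dimension must be $2e+2m-(2p+1)=1$. In the coordinates $\alpha_j=w_j/w_m$ on $\Delta_m$, and with $r'=rw_m^\ell>0$, these equations are
\begin{equation}\label{eq:ends} g_{m+1}(\gamma)=\dots=g_p(\gamma)=0,\qquad g_m(\gamma)=r',\qquad g_j(\gamma)=r'\alpha_j^\ell\quad(j<m). \end{equation}
The quotient $\cP^e/\C^*$ is a non-empty locally closed subvariety of dimension $e-1$ in a weighted projective space. By the theorems of Bertini and B\'ezout, the first $e-1$ equations cut out a finite, non-empty set of $\C^*$-orbits, on which $g_0,\dots,g_m$ do not vanish. So for each $r'$ the system \eqref{eq:ends} has the same finite number $\mathsf N>0$ of solutions, and these form $\mathsf N$ ends as $r'\to0$.

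For fixed $r'$ the system is holomorphic and transverse. The linearized Floer operators are complex linear by Lemma \ref{lem:alg}. So all $\mathsf N$ ends have the same sign. We conclude that $\eta(\xi)=\pm\mathsf N$, and a multiple of $\xi$ is a semi-dilation. Since $H$ can be taken arbitrarily small on $W$, this gives $\fc(W)\le d$. \qed \medskip

The qualitative form of the next statement is due to McLean and Zhou \cite{McLean,Zhou}. We include a proof in order to obtain the sharp bound.

\begin{prop} If $\fc(U)<a$, then every $x\in U$ lies on a polynomial curve of degree at most $a$. \end{prop}

Flatten $\phi$ near $x$ once and for all, and take a large $W=\{\phi\le t_0\}$. We first find a holomorphic disk through $x$. Use admissible Hamiltonians $H_\varepsilon=H_0+\varepsilon h$, where $H_0$ vanishes on $W$ and its constant orbits are the points of $W$. Choose $H_0$ and $m$ far enough out in the direct system that a semi-dilation of action less than $a$ is represented for all small $\varepsilon$. Choose regular almost complex structures which converge, as $\varepsilon\to0$, to one equal to $J_0$ on $W$.

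Since $\eta\neq0$, there are trajectories $u_\varepsilon$ of energy at most $a$ from a non-constant orbit to $x$. Translate them so that they first touch $\partial B$ at $s=0$. A subsequence converges to a solution $u$ for $H_0$. On $\{s\le0\}$ the maps $e^{2\pi\varepsilon s}\zeta(u_\varepsilon)$ are bounded holomorphic functions of $\tau$ which vanish at $0$. So $u$ extends to a non-constant map on $\C_\tau$ with $u(0)=x$. It is $J_0$-holomorphic on $u^{-1}(W)$.

Along some sequence $s_i\to\infty$ the loops $u(s_i,\cdot)$ converge to an orbit of $H_0$. By \eqref{eq:action} this orbit has positive action, so it lies outside $W$. Let $t_1\in(t_0-1,t_0)$ be a regular value of $\phi\circ u$. The component of $u^{-1}\{\phi<t_1\}$ which contains $0$ is then relatively compact. It is also simply connected. Indeed, on a bounded complementary region $\Sigma$, Stokes' theorem and $\partial_sH\le0$ would bound the energy by $\int_{\partial\Sigma}u^*\lambda$. This is negative, because $\phi\circ u$ increases as we enter $\Sigma$. The Riemann mapping theorem now gives a holomorphic map $F$ from the closed unit disk to $U$, of area at most $a$, with $F(0)=x$ and with $\phi\circ F=t_1$ on the boundary.

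Next we let $t_0\to\infty$. Let $T(r)$ be the mean of $\phi\circ F$ on $\{|\tau|=r\}$. Then $rT'(r)$ is the area of the image of $\{|\tau|\le r\}$, so $rT'(r)\le a$. Let $r_0$ be the largest radius such that $|F-x|\le1$ on $\{|\tau|\le r_0\}$. For $r\geq r_0$ we obtain
$$T(r)\le C+a\log(r/r_0),$$
with $C$ independent of $t_0$. Since $T(1)=t_1$, we see that $r_0\to0$. The function $\phi\circ F$ is subharmonic and bounded below, so by Poisson's formula its maximum on $\{|\tau|\le r\}$ is at most $3T(2r)+C$. Hence the maps $F(r_0\tau)$ obey a uniform polynomial bound on disks which exhaust $\C$. A subsequence converges to a polynomial map $\gamma:\C\to U$ with $\gamma(0)=x$ and $\max_{|\tau|\le1}|\gamma-x|=1$. Its degree equals its area, which is at most $a$. \qed

\section{Comments on the semi-dilation condition}

\begin{ex} Let $U\subset\C^{n+1}$ be a smooth connected hypersurface of degree $k\le n$. The lines in $U$ through a given point are cut out by $k$ equations in $\PP^n$, so $\fc(U)=1$. The closure of $U$ may be arbitrarily singular at infinity. Similarly, every smooth connected affine variety with a non-trivial algebraic action of the additive group admits a semi-dilation. \end{ex}

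We now prove Corollary \ref{cor:lag}. Viterbo's transfer map to a Weinstein neighborhood of $L$ commutes with $\delta$, so $T^*L$ admits a semi-dilation. For closed spin $L$, the equivariant symplectic cohomology of $T^*L$ is $H_{n-*}^{S^1}(\mathcal LL)$, compatibly with the inclusion of constant loops \cite{Viterbo,Zhao}. Hence some class
$$[L]\otimes[\pt]+\sum_{j\geq1}h_j\otimes[\C\PP^j]\ \in\ H_n(L\times BS^1;\Q)$$
vanishes in the Borel construction of the space of contractible loops. The circle orbits in that space evaluate to contractible loops in $L$. So evaluation induces a homomorphism from the fundamental group of the Borel construction to $\pi_1L$, and therefore a map to $B\pi_1L$. On $L\times BS^1$ this is the projection to $L$ followed by the classifying map. It kills the terms with $j\geq1$, so it kills $[L]$. \qed \medskip

If $U$ is defined over $\R$, then $\lambda$ vanishes on the real locus. The corollary thus applies to every compact spin component of $U(\R)$.

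\begin{rem} The dilations of \cite{Zhou,Li} satisfy the stronger condition $\delta\xi=1\otimes\su^0$. Suppose that $H^{2i}(U;\Q)=0$ for all $i>0$. Then the even part of $\delta\xi$ is a non-zero element of $\Q[\su^{-1}]$, and multiplying by a power of $\su$ and a scalar gives a dilation. So under this hypothesis dilations also characterize $\A^1$-uniruledness. We do not know whether the hypothesis can be removed. \end{rem}

\section{Free curves on Fano manifolds}

In section 5, the invariant $\eta(\xi)$ was a multiple of the degree of the cone $\cP^e$. We now prove Theorem \ref{thm:fano} by identifying $N_\beta$ with a similar degree.

Let $X\subset\PP^N$ be a Fano manifold. Put $d=c_1(\beta)$, and let $k$ be the degree of $\beta$ in $\PP^N$; we may assume that $k>0$. Choose a very general point $x$, so that every non-constant map $\PP^1\to X$ through $x$ is free \cite[II.3.11]{Kollar}. Free maps have $c_1\geq2$. The rational curves with $c_1=1$ form a bounded family, so they lie in a proper closed subset $X_1$, and we may assume that $x\notin X_1$.

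Let $\overline M_x$ be the fibre over $x$ of the evaluation map on $\overline M_{0,1}(X,\beta)$. It has a virtual class of dimension $d-2$, and
$$N_\beta=\int_{[\overline M_x]^{vir}}c_1(\mathbb L)^{d-2},$$
where $\mathbb L$ is the cotangent line at the marked point.

\begin{lem}\label{lem:contract} There is a morphism $\Pi$ from $\overline M_x$ to a weighted projective space, such that a positive power of $\mathbb L$ is the pullback of an ample line bundle. The image of a stable map records exactly the following data, up to isomorphism: the map on the marked component, and the attaching points and degrees of the trees attached to that component. \end{lem}

Choose coordinates with $x=[1:0:\dots:0]$. In a family of stable maps $(C,\infty,f)$, the line bundle $\cO_C(\infty)$ contracts $C$ onto a $\PP^1$-bundle, collapsing all components except the marked one. Locally on the base, choose a coordinate $\tau$ on this bundle with its pole at the marked point. Then $(f,\tau)$ is a family of unmarked stable maps to $\PP^N\times\PP^1$ of bidegree $(k,1)$.

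We use Givental's lemma \cite{Givental}, \cite[Lemma 2.6]{LLY}. It gives an $\mathrm{Aut}(\PP^1)$-equivariant morphism from the space of such maps to the projective space of tuples $(P_0,\dots,P_N)$ of polynomials of degree at most $k$. The tuple consists of the coprime polynomials which define the parameterized component, multiplied by $\prod(\tau-\tau_i)^{k_i}$. Here $\tau_i$ and $k_i$ are the attaching points and degrees of the trees.

In our case no tree is attached at $\infty$, and $f(\infty)=x$. So we can make $P_0$ monic of degree $k$, and the other $P_a$ have smaller degree. Translate $\tau$ so that the coefficient of $\tau^{k-1}$ in $P_0$ vanishes. The coordinate $\tau$ is now determined by the trivialization $d(1/\tau)$ of $\mathbb L$. Hence the coefficient of $\tau^{k-j}$ in $P_a$ is a global section of $\mathbb L^{j}$, for $1\le j\le k$.

If all these sections vanished at a point, the marked component would be constant and would carry a single node, contradicting stability. So they define the required morphism. \qed \medskip

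Let $M_x\subset\overline M_x$ be the open locus of maps with irreducible domain, and let $Z$ be its complement.

\begin{lem}\label{lem:small} $\Pi(Z)$ is empty or has dimension at most $d-3$. \end{lem}

Consider the stable maps whose marked component $f_0$ has class $\beta_0$ and carries trees of classes $\beta_1,\dots,\beta_l$, with $l\geq1$. Since $X$ is Fano, $c_1(\beta_i)\geq1$ for $i\geq1$. The map $f_0$ is constant or free. So the parameterized maps $f_0$ with $f_0(\infty)=x$ form a variety of dimension $c_1(\beta_0)$.

If $c_1(\beta_i)=1$, the attaching point $\tau_i$ lies in $f_0^{-1}(X_1)$, which is finite because $x\notin X_1$. If $c_1(\beta_i)\geq2$, it contributes at most one parameter. In both cases it contributes at most $c_1(\beta_i)-1$. By stability, the two-dimensional group of affine changes of $\tau$ acts on these data with finite stabilizers. The image under $\Pi$ therefore has dimension at most
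$$c_1(\beta_0)+\sum_{i=1}^l\big(c_1(\beta_i)-1\big)-2=d-2-l .$$
There are finitely many such types, so the lemma follows. \qed \medskip

All maps in $M_x$ are free. So $M_x$ is smooth of dimension $d-2$, and the virtual class restricts to its fundamental class. Thus $[\overline M_x]^{vir}$ is the class of the closure of $M_x$ plus a cycle of dimension $d-2$ supported on $Z$. By Lemma \ref{lem:small}, the second term pushes forward to zero under $\Pi$. The map $\Pi$ is injective on isomorphism classes in $M_x$. So the first term pushes forward to an effective cycle, which is non-zero exactly when $M_x$ is non-empty. By Lemma \ref{lem:contract}, $N_\beta$ is a positive multiple of the degree of that cycle. Finally, free maps deform to pass through a general point, so $M_x$ is non-empty exactly when $\beta$ is the class of a free map. This proves Theorem \ref{thm:fano}. \qed \medskip

To deduce Theorem \ref{thm:kollar} we need one standard fact.

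\begin{lem}\label{lem:span} On a Fano manifold, the classes of free maps span $H_2(X;\Q)$. \end{lem}

By Kodaira vanishing and the cone theorem, $H_2(X;\Q)$ is spanned by rational curves. Let $C$ be one. Since $X$ is rationally connected, any point of $C$ can be joined to a very general point by a free curve \cite[IV.3.9, V.2.13]{Kollar}. Attach many such teeth to $C$. By \cite[II.7.9]{Kollar}, a subcomb with at least one tooth deforms to a map with irreducible domain. Non-free maps of bounded degree lie in a proper closed subset of $X$, which does not contain the subcomb. So the general member of this deformation is free, and $[C]$ is a difference of sums of free classes. \qed \medskip

Now let $X'$ be smooth, projective and symplectically deformation equivalent to the Fano manifold $X$. This means that there is a diffeomorphism under which their K\"ahler forms are joined by a path of symplectic forms. Algebraic and symplectic Gromov--Witten invariants agree \cite{LT}, and genus zero descendants are determined by the primary invariants. So the numbers $N_\beta$ of $X$ and $X'$ agree. By Theorem \ref{thm:fano}, if $\beta$ is a free class on $X$, then every point of $X'$ lies on a genus zero stable map of class $\beta$.

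Consider the maximal rationally connected fibration of $X'$ \cite[IV.5]{Kollar}. This is a proper surjection $\pi:X^\circ\to T$, with $X^\circ\subset X'$ open, such that every rational curve which meets a very general fibre is contained in that fibre. If $X'$ is not rationally connected, then $\dim T>0$. Let $E$ be the closure of the preimage of a non-zero effective divisor on $T$. A genus zero stable map through a very general point lies in a fibre, and so misses $E$. Hence $E\cdot\beta=0$ for all free classes $\beta$ of $X$. By Lemma \ref{lem:span}, $[E]=0$ in $H^2(X';\Q)$. This is impossible for a non-zero effective divisor on a projective variety, and Theorem \ref{thm:kollar} follows. \qed

\begin{rem} The Fano condition is essential to Lemma \ref{lem:small}, where it excludes trees with $c_1\le0$. The argument does not settle Koll\'ar's conjecture for arbitrary rationally connected varieties. \end{rem}

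\section{A consequence predicted by mirror symmetry}

In the mirror construction of \cite[section 8]{Pom12}, the potential of a Fano manifold is a sum of tangential classes. Its critical values are expected to be the eigenvalues of quantum multiplication by $c_1$. For toric Fano manifolds the potential has positive coefficients, and its minimum on the positive real locus is a critical value. Theorem \ref{thm:fano} gives a counterpart for all Fano manifolds. The passage from positive periods to an eigenvalue is familiar from work on the Gamma conjecture; see \cite{GHIKLS}.

\begin{cor} For every Fano manifold of dimension $n\geq1$, the operator $E=c_1\star$ on small quantum cohomology, with all Novikov variables set to $1$, has a positive real eigenvalue. \end{cor}

Put $p_0=1$, $p_1=0$ and $p_d=\sum_{c_1(\beta)=d}N_\beta\geq0$. In the notation of Lemma \ref{lem:contract}, $N_\beta$ is the degree of a cycle of dimension $d-2$ in a weighted projective stack. This cycle has integer multiplicities, and the weights are at most $k\le Cd$. So $N_\beta\geq(Cd)^{-d}$ for every free class $\beta$. Multiples of free classes are free. Hence the series $\widehat G(t)=\sum d!\,p_dt^d$ has finite radius of convergence.

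Let $\Theta$ act on $H^{2j}(X)$ as multiplication by $n-j$. The fundamental solution of the quantum differential equation \cite{Givental}, applied to the point class and multiplied by $t^{-\Theta}$, is a series $\sum s_dt^d$ in even cohomology with
$$(d+\Theta)s_d=Es_{d-1},\qquad \textstyle\int_Xs_d=p_d\quad(d\geq0).$$
So $\widehat s=\sum_{d\geq0}d!\,s_dt^d$ converges near $0$, and satisfies
$$(1-tE)\,t\partial_t\widehat s=(tE-\Theta)\widehat s+\Theta s_0 .$$
It follows that $\widehat G=\int_X\widehat s$ continues analytically along any path which avoids $0$ and the reciprocals of the eigenvalues of $E$. Its coefficients are non-negative, so by Pringsheim's theorem its radius of convergence is a singular point. The reciprocal of this radius is therefore an eigenvalue of $E$. \qed

\begin{thebibliography}{99}

\bibitem{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

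\bibitem{BO} F. Bourgeois and A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

\bibitem{Braverman} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, CRM Proc. Lecture Notes 38 (2004).

\bibitem{Budur} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007).

\bibitem{DL} J. Denef and F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem{GHIKLS} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li and Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, preprint (2024).

\bibitem{GP1} S. Ganatra and D. Pomerleano, \emph{A Log PSS morphism with applications to Lagrangian embeddings}, arXiv:1611.06849.

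\bibitem{GP2} S. Ganatra and D. Pomerleano, \emph{Symplectic cohomology rings of affine varieties in the topological limit}, arXiv:1811.03609.

\bibitem{Givental} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem{GH} J. Gutt and M. Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018).

\bibitem{KM} S. Keel and J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kollar98} J. Koll\'ar, \emph{Low degree polynomial equations: arithmetic, geometry and topology}, Progr. Math. 168 (1998).

\bibitem{LT} J. Li and G. Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).

\bibitem{Li} Y. Li, \emph{Exact Calabi--Yau categories and odd-dimensional Lagrangian spheres}, Quantum Topol. 15 (2024).

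\bibitem{LLY} B. Lian, K. Liu and S.-T. Yau, \emph{Mirror principle I}, Asian J. Math. 1 (1997).

\bibitem{Mandel} T. Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, preprint (2019).

\bibitem{McLean} M. McLean, \emph{Symplectic invariance of uniruled affine varieties and log Kodaira dimension}, Duke Math. J. 163 (2014).

\bibitem{Pom12} D. Pomerleano, \emph{Curved string topology and tangential Fukaya categories II}, arXiv preprint (2012).

\bibitem{Pom21} D. Pomerleano, \emph{Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem{Ruan} Y. Ruan, \emph{Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999).

\bibitem{SS} P. Seidel and J. Solomon, \emph{Symplectic cohomology and $q$-intersection numbers}, Geom. Funct. Anal. 22 (2012).

\bibitem{Tian} Z. Tian, \emph{Symplectic geometry of rationally connected threefolds}, Duke Math. J. 161 (2012).

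\bibitem{Viterbo} C. Viterbo, \emph{Functors and computations in Floer homology with applications}, Part I, Geom. Funct. Anal. 9 (1999); Part II, preprint.

\bibitem{Voisin} C. Voisin, \emph{Rationally connected $3$-folds and symplectic geometry}, Ast\'erisque 322 (2008).

\bibitem{Zhao} J. Zhao, \emph{Periodic symplectic cohomologies and obstructions to exact Lagrangian immersions}, Ph.D. thesis, Columbia University, 2016.

\bibitem{Zhou} Z. Zhou, \emph{Symplectic fillings of asymptotically dynamically convex manifolds II: $k$-dilations}, Adv. Math. 406 (2022).

\end{thebibliography}

\end{document}
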